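\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PA}{\mathtt{PA}}
\newcommand{\Calc}{\mathcal{C}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\Proof}{\mathcal{D}}
\newcommand{\NatSet}{\mathbb{N}}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Shift}{\mathrm{Shift}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title[Undecidability of $k$-Provability in Peano Arithmetic]
{Finite Approximations of Oracles and the Undecidability of
$k$-Provability in Peano Arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aschieri and Berardi interpret classical proofs by replacing oracles with approximations indexed by finite states of knowledge. A similar replacement works in proofs with few lines: such a proof cannot distinguish a long sum $z+p_1+\dots+p_N$ of variables from an oracle applied to $z$. We deduce that $k$-provability is undecidable for the usual Hilbert-style formalizations of Peano Arithmetic in the language $0,S,+,\times$, which answers a question from the problem list of Clote and Kraj\'{\i}\v{c}ek. In fact, for every sufficiently large fixed $k$, the set of sentences having a proof with at most $k$ lines is $\Sigma^0_1$-complete. The result covers the calculi of Kleene and of Mendelson, with or without the Leibniz schema. We also show that the least number of lines of a theorem cannot be computably approximated within a sublinear factor, and that the conclusion of Kreisel's Conjecture admits no bound on the number of lines depending on $k$ alone.
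\end{abstract}

\maketitle

\section{Introduction}

In what follows $\PA$ is first order Peano Arithmetic in the language $\Lang=\{0,S,+,\times,=\}$, where $+$ and $\times$ are function symbols. It is presented by a Hilbert calculus, such as those of Kleene \cite{Kleene} and Mendelson \cite{Mendelson}. We write $\num n$ for the numeral $S^n0$, and $\ell(A)$ for the least number of lines in a proof of the formula $A$, with $\ell(A)=\infty$ if there is no proof. The \emph{$k$-provability problem} asks, given $A$ and $k$, whether $\ell(A)\le k$. A bound on the number of lines puts no bound on the terms occurring in them, so the obvious search need not terminate.

Whether this problem is decidable was asked in the list of open problems \cite{CloteKrajicek}. Santos and Kahle \cite{SantosKahle} obtained decidability in special cases and recorded the general question as open; we know of no later solution. In this paper we answer it in the negative: \emph{for every sufficiently large $k$, the set of sentences $A$ with $\ell(A)\le k$ is $\Sigma^0_1$-complete}. We build on work of Parikh, Goldfarb, Yukami and Hrube\v{s}, and use terminology of Aschieri and Berardi, all of which we now review.

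\textit{Counting lines and unification.} Parikh \cite{Parikh} proved that $k$-provability is decidable when addition and multiplication are represented by relation symbols. For the same system he proved Kreisel's Conjecture: if all the formulas $A(\num n)$ have proofs with a bounded number of lines, then $\forall xA(x)$ is provable. His method reduces the search for a proof to a unification problem, and was developed further by Farmer \cite{Farmer}. With a binary function symbol one meets second order unification, which is undecidable by a theorem of Goldfarb \cite{Goldfarb}. From this, Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{KP} deduced that one cannot decide whether a sequent has a proof with a prescribed skeleton of rules.

To pass from a prescribed skeleton to a prescribed number of lines, one must exclude all unintended proofs. Buss \cite{Buss} achieved this for Gentzen's sequent calculus of pure logic, by an exact count of inferences. In $\PA$ the induction schema supplies many more unintended proofs, and some of them are surprisingly short.

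\textit{Arithmetic in a bounded number of lines.} Yukami \cite{Yukami} showed how induction gives proofs of bounded length for statements about arbitrarily large terms. For instance, all equations $\num a+\num b=\num{a+b}$ have such proofs. If the same were true of multiplication, Matiyasevich's Theorem would make $k$-provability undecidable. Hrube\v{s} \cite{Hrubes} followed this route to refute Kreisel's Conjecture for several theories close to $\PA$. One of them is $\PA$ with a symbol for subtraction. Another is $\PA$ with a new function symbol about which nothing is assumed. The idea that one extra function symbol makes multiplication cheap is his, and our upper bound follows it. What remains is to manage without the extra symbol, in a language whose terms denote only polynomials with nonnegative coefficients.

\textit{Oracles and their finite approximations.} In order to realize Excluded Middle, Aschieri and Berardi \cite{AB} add to their language oracles $X$ which no program computes. They write realizers with these ideal symbols, and then replace a term $t$ by its approximation $t[s]$, an ordinary program depending on a finite state $s$. The replacement works because a computation consults only finitely much information about $X$. An approximation embodies universal hypotheses which may be false. Accordingly, a realizer of an atomic formula returns a finite set of atoms to be learned, and guarantees the formula when there is nothing to learn. The realizers of several atomic premises are merged by a union. Their construction rests in turn on the update procedures of Avigad \cite{Avigad}.

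\textit{Approximating an oracle inside a proof.} Our construction resembles this scheme, with a short proof in the role of the computation. Our oracle $X$ tests equality, which no term of $\Lang$ can do, and a universal hypothesis $H$ says that it does so. A state is a finite set $s=\{p_1,\dots,p_N\}$ of variables, and the approximation of $X(t)$ at $s$ is
\[(\cdots((t+p_1)+p_2)+\cdots)+p_N.\]
Under the hypothesis $H[s]$, every true instance of a fixed Diophantine formula has a proof whose length depends neither on the instance nor on $s$. Of course $H[s]$ is false. However, in order to falsify it, a proof has to learn of each link ``$+\,p_i$'' that it really is an addition. Each axiom learns this of boundedly many links, and inference rules only merge what their premises have learned. A short proof therefore misses some link, and we may read that link as the oracle itself. Under this reading the proof is sound and $H[s]$ is satisfied. This excludes all the unintended proofs at once.

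\textit{Plan of the Paper.} In \S\ref{section-calculus} we specify the calculi to which our results apply, introduce states and approximations, and construct the short proofs. In \S\ref{section-reading} we attach a finite realizer to every proof and prove an Adequacy Theorem. From it we derive the Main Theorem and two corollaries. In \S\ref{section-conclusion} we compare the method with earlier ones and list what it leaves open.

\section{The Proof Calculus}\label{section-calculus}

In this section we show that an approximation of the oracle is as useful as the oracle for shortening proofs. Since the number of lines depends on the formalization, we treat a class of calculi. Whenever we write $A[t/x]$, we assume that $t$ is free for $x$ in $A$.

\begin{defi}[Hilbert Calculi for $\PA$]\label{def-calculus}
Consider the following axioms and rules, where $x$ is not free in $B$.
\begin{enumerate}[(1)]
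\item Finitely many schemata of propositional tautologies, and Modus Ponens.
\item The axioms $\forall xA\to A[t/x]$ and $A[t/x]\to\exists xA$.
\item The axioms
\begin{gather*}
\forall x(A\to C)\to(\forall xA\to\forall xC),\qquad B\to\forall xB,\\
\forall x(B\to A)\to(B\to\forall xA),\qquad \forall x(A\to B)\to(\exists xA\to B).
\end{gather*}
\item The rules
\[\frac{A}{\forall xA}\qquad\frac{B\to A}{B\to\forall xA}\qquad\frac{A\to B}{\exists xA\to B}\]
\item Finitely many theorems of $\PA$, called \emph{basic axioms}. A quantifier free basic axiom may come with all its substitution instances.
\item The induction axioms $A[0/x]\wedge\forall x(A\to A[Sx/x])\to\forall xA$. The two premises may be curried, and the conclusion may be $A$ instead of $\forall xA$.
\item The Leibniz axioms $t=u\to(A[t/x]\to A[u/x])$.
\end{enumerate}
A \emph{Hilbert calculus for $\PA$} consists of (1), (5), (6), at least one of the first two rules in (4), and any selection of the other schemata and rules. We require that its part (1)--(4) be complete for classical predicate logic without equality, in every signature, and that the whole calculus prove exactly the theorems of $\PA$.
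\end{defi}

The calculi of \cite{Kleene} and \cite{Mendelson} are of this kind, with the axioms of equality among the basic axioms, and they remain so if (7) is added. Axioms may contain free variables. A proof is a finite sequence of formulas, and we fix a justification for each line. If a line is justified by (2), (3), (4) or (6), we call the displayed variable $x$ its \emph{quantified variable}.

We fix one such calculus $\Calc$ for the rest of the paper, and a number $c\ge3$ such that no basic axiom has more than $c$ variables.

\begin{defi}[Parameters and States]
We split the variables into two infinite decidable sets, the \emph{ordinary variables} and the \emph{parameters}, in such a way that the finitely many basic axioms contain only ordinary variables. A \emph{state} is a finite set of parameters. We list its elements in the order of a fixed enumeration.
\end{defi}

The calculus itself makes no distinction between the two kinds of variables.

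\begin{defi}[Ideal Proofs and Instantiations]\hfill
\begin{enumerate}[(1)]
\item $\Calc^+$ is the calculus $\Calc$ over $\Lang$ enlarged with new function symbols, constants included. All schemata, in particular induction, range over the larger language. No axiom about the new symbols is added.
\item An \emph{ideal proof} is a proof of $\Calc^+$ in which no parameter occurs.
\item An \emph{instantiation} $*$ assigns to each new $n$-ary symbol $F$ a term $\tau_F(z_1,\dots,z_n)$ of $\Lang$, in which every variable other than the placeholders $z_1,\dots,z_n$ is a parameter. It acts on terms and formulas by $F(t_1,\dots,t_n)^*=\tau_F(t_1^*,\dots,t_n^*)$, leaving all other symbols unchanged.
\end{enumerate}
\end{defi}

By renaming variables, every theorem of $\Calc^+$ without parameters has an ideal proof.

\begin{lem}\label{lemma-instantiation}
If $A$ has an ideal proof with $k$ lines, then $\ell(A^*)\le k$ for every instantiation $*$.
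\end{lem}

\begin{proof}
Apply $*$ to every line. For an ordinary variable $x$ we have $(C[t/x])^*=C^*[t^*/x]$, and likewise for simultaneous substitutions. Hence each axiom and each inference keeps its form. Every variable in the image of a term or of an atomic formula either occurred there before or is a parameter, and no parameter is quantified in the new sequence. So the conditions ``$t$ is free for $x$'' and ``$x$ is not free in $B$'' are preserved.
\end{proof}

We single out one new unary symbol $X$, the \emph{oracle}, and write $\Lang_X$ for $\Lang\cup\{X\}$. Terms and formulas of $\Lang_X$ are always assumed to be without parameters.

\begin{defi}[Approximation]
Let $s=\{p_1,\dots,p_N\}$ be a state, and $E$ a term or a formula of $\Lang_X$. The \emph{approximation} $E[s]$ is the image of $E$ under the instantiation
\[\tau_X(z)=(\cdots((z+p_1)+p_2)+\cdots)+p_N.\]
\end{defi}

\begin{defi}[The Hypothesis $H$]
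Let $\langle u,v\rangle$ abbreviate the term $(u+v)\times(u+v)+u$. We denote by $H$ the sentence
\[\forall u\forall v\,\bigl(X\langle u,v\rangle=0\leftrightarrow\neg\,u=v\bigr).\]
\end{defi}

We now construct two ideal proofs, one for addition and one for multiplication. Let $F,G,K$ be new unary symbols and $L$ a new ternary symbol. We use the abbreviations
\begin{align*}
e(x,y)&:=X\langle y,\ F0\times x\rangle,\\
\Com(F)&:=\forall x\ F(Sx)=S(Fx),\\
\Shift&:=\forall x\forall y\forall w\ \ L\bigl(x,y,e(Gx,Ky)+w\bigr)=e(x,y)+L(Sx,Fy,w).
\end{align*}
The formula $\Shift$ is adapted from Goldfarb's encoding of multiplication \cite{Goldfarb}.

\begin{lem}\label{lemma-ideal}
The following formulas have ideal proofs.
\begin{enumerate}[\em(1)]
\item $\Com(F)\to\forall x\ x+F0=Fx$.
\item $\forall x\forall y\forall w\,\bigl(w=0\to L(x,y,w)=L(x,y,0)\bigr)$.
\item $\Com(F)\to\Com(G)\to\Com(K)\to\Shift\to H\to F0\times G0=K0$, with implications associated to the right.
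\end{enumerate}
\end{lem}

\begin{proof}
We argue inside $\Calc^+$. We may use predicate logic, induction, and any theorem of $\PA$ with arbitrary terms substituted for its free variables. The Leibniz schema may be absent, so we never replace equals by equals under a new symbol, except by means of (2).
\begin{enumerate}[(1)]
\item By induction on $x$. We have $0+F0=F0$. If $x+F0=Fx$, then
\[Sx+F0=S(x+F0)=S(Fx)=F(Sx).\]

\item By induction on $w$. The base case follows from reflexivity, and the step from $\neg\,Sw=0$.

\item Assume the five premises. Write $\alpha,\beta,\gamma$ for the terms $F0,G0,K0$, and suppose that $\alpha\times\beta\ne\gamma$. We first prove
\begin{equation}\label{eq-descent}
\forall x\forall y\,\bigl(y=\alpha\times x\ \to\ Fy=\alpha\times Sx\ \wedge\ L(Sx,Fy,0)<L(x,y,0)\bigr),
\end{equation}
where the order is defined from $+$ as usual. Let $y=\alpha\times x$. By (1), applied to $F$, $K$ and $G$,
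\[Fy=\alpha\times Sx,\qquad Ky=\alpha\times x+\gamma,\qquad \alpha\times Gx=\alpha\times x+\alpha\times\beta.\]
Thus $Ky\ne\alpha\times Gx$. The instance of $H$ at these two terms gives $e(Gx,Ky)=0$, hence $e(Gx,Ky)+0=0$. The instance of $H$ at $y$ and $\alpha\times x$ gives $e(x,y)\neq0$. By (2), and by $\Shift$ with $0$ for $w$,
\[L(x,y,0)=L\bigl(x,y,e(Gx,Ky)+0\bigr)=e(x,y)+L(Sx,Fy,0).\]
This proves \eqref{eq-descent}. Next we prove, by induction on $n$,
\[\forall x\forall y\,\bigl(y=\alpha\times x\to n\le L(x,y,0)\bigr).\]
The base case is trivial. For the step, let $y=\alpha\times x$, and instantiate the induction hypothesis at the terms $Sx$ and $Fy$. With \eqref{eq-descent} this yields $n\le L(Sx,Fy,0)<L(x,y,0)$, so $Sn\le L(x,y,0)$.

Finally, substitute $S(L(0,0,0))$ for $n$, and $0$ for $x$ and $y$. We obtain $S(L(0,0,0))\le L(0,0,0)$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

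\begin{lem}\label{lemma-tables}
There is a number $k$ such that, for all $a,b\in\NatSet$ and all states $s$,
\[\ell\bigl(H[s]\to\num a+\num b=\num{a+b}\bigr)\le k\qquad\text{and}\qquad
\ell\bigl(H[s]\to\num a\times\num b=\num{ab}\bigr)\le k.\]
\end{lem}

\begin{proof}
Here ``bounded'' means bounded independently of $a,b,s$. Consider the formulas $\forall x\ t=t$ and $\forall x\forall y\forall w\ t=t$ in which all free variables are parameters. They have proofs of bounded length by Lemma \ref{lemma-instantiation}, being instantiations of $\forall x\ Fx=Fx$ and of $\forall x\forall y\forall w\ L(x,y,w)=L(x,y,w)$.

For addition, let $d$ be a new constant. By Lemma \ref{lemma-ideal}(1) there is an ideal proof of $\Com(F)\to H\to d+F0=Fd$. Instantiate $d$ by $\num a$, the term $Fz$ by $S^bz$, and $X$ by its approximation at $s$. Then $\Com(F)$ becomes $\forall x\ S^{b+1}x=S^{b+1}x$, and Modus Ponens gives the first claim.

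For multiplication, put
\[e_i:=\bigl(X\langle S^{ai}y,\ \num a\times S^ix\rangle\bigr)[s]\qquad(0\le i\le b).\]
In Lemma \ref{lemma-ideal}(3), instantiate $X$ by its approximation at $s$, and take
\begin{gather*}
\tau_F(z)=S^az,\qquad\tau_G(z)=S^bz,\qquad\tau_K(z)=S^{ab}z,\\
\tau_L(x,y,w)=e_0+(e_1+\cdots+(e_{b-1}+w)\cdots),
\end{gather*}
where the last term is $w$ if $b=0$. Then $e(x,y)^*$ is $e_0$ and $e(Gx,Ky)^*$ is $e_b$. Substituting $Sx$ for $x$ and $S^ay$ for $y$ turns $e_i$ into $e_{i+1}$. Hence the two sides of the equation in $\Shift^*$ are one and the same term,
\[e_0+(e_1+\cdots+(e_b+w)\cdots).\]
The two sides also coincide in each of the three formulas $\Com(\cdot)^*$. So these four premises have proofs of bounded length, and four applications of Modus Ponens give the second claim.
\end{proof}

We call \emph{Diophantine} a formula $\sigma(x)$ of the form $\exists z_1\dots\exists z_m(\theta_1\wedge\dots\wedge\theta_j)$, where each $\theta_i$ is an equation $u=S0$, $u+v=w$ or $u\times v=w$, and $u,v,w$ are among the ordinary variables $x,z_1,\dots,z_m$. We use the Davis--Putnam--Robinson--Matiyasevich Theorem \cite{Matiyasevich} in the following form: \emph{from an index of a recursively enumerable set $W\subseteq\NatSet$ one can compute a Diophantine formula which defines $W$ in $\NatSet$.} The restricted shape of the equations is obtained by introducing an unknown for each subterm.

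\begin{thm}[Bounded Completeness]\label{theorem-completeness}
For every Diophantine formula $\sigma(x)$ there is a number $k_\sigma$ such that, for all states $s$ and all $n$ with $\NatSet\models\sigma(\num n)$,
\[\ell\bigl(H[s]\to\sigma(\num n)\bigr)\le k_\sigma.\]
\end{thm}

\begin{proof}
Let $d_0,\dots,d_m$ be new constants, and let $\theta_i'$ be $\theta_i$ with these constants in place of $x,z_1,\dots,z_m$. Fix an ideal proof of the logically valid formula
\[(H\to\theta_1')\to\dots\to(H\to\theta_j')\to H\to\sigma(d_0).\]
If $\sigma(\num n)$ is true, instantiate $d_0$ by $\num n$, the other constants by the numerals of witnesses, and $X$ by its approximation at $s$. Each of the $j$ premises becomes either a formula of Lemma \ref{lemma-tables} or the formula $H[s]\to S0=S0$. The latter has a proof of bounded length by Lemma \ref{lemma-instantiation}. We conclude by $j$ applications of Modus Ponens.
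\end{proof}

\section{A Learning-Based Reading of Short Proofs}\label{section-reading}

In this section we show that a proof which is short with respect to $s$ cannot exploit the falsity of $H[s]$. The Main Theorem will follow.

Let $M$ be a model of $\PA$ and $g:M\to M$ a function definable in $M$. We write $(M,g)$ for the $\Lang_X$-structure in which $X$ denotes $g$. For each parameter $p$ we define a way of evaluating the expressions of $\Lang$ in which the link ``$+\,p$'' calls $g$.

\begin{defi}[Reading at a Parameter]
Let $p$ be a parameter and $\rho$ an assignment of elements of $M$ to the variables. We define $\val_p(t,\rho)$ by recursion on the term $t$ of $\Lang$.
\begin{enumerate}[(1)]
\item $\val_p(x,\rho)=\rho(x)$ for every variable $x$, including $p$.
\item $\val_p(t+u,\rho)=g(\val_p(t,\rho))$ if the term $u$ is the variable $p$.
\item $\val_p(t+u,\rho)=\val_p(t,\rho)+\val_p(u,\rho)$ if $u$ is any other term.
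\item The symbols $0,S,\times$ are evaluated as in $M$.
\end{enumerate}
We put $\rho\models_p t=u$ if $\val_p(t,\rho)=\val_p(u,\rho)$, and extend $\models_p$ to all formulas of $\Lang$ by the usual clauses for connectives and quantifiers. A formula $A$ is \emph{$p$-valid} if $\rho\models_pA$ for all $\rho$.
\end{defi}

Clause (2) applies whether the occurrence of $p$ is free or bound.

\begin{lem}\label{lemma-reading}
Let $p$ be a parameter and $A$ a formula of $\Lang$.
\begin{enumerate}[\em(1)]
\item Whether $\rho\models_pA$ depends only on the values of $\rho$ at the free variables of $A$, and this condition on those values is definable in $M$. If $p$ does not occur in $A$, it is ordinary satisfaction.
\item Suppose that none of the variables $\vec x$ and none of the terms $\vec t$ is the variable $p$. Let $\rho'$ be $\rho$ modified by $\rho'(x_i)=\val_p(t_i,\rho)$. Then $\rho\models_pA[\vec t/\vec x]$ if and only if $\rho'\models_pA$.
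\item Let $C$ be a formula of $\Lang_X$, let $s$ be a state with $p\in s$, and let $\rho$ assign $0$ to all parameters. Then $\rho\models_pC[s]$ if and only if $\rho$ satisfies $C$ in $(M,g)$.
\end{enumerate}
\end{lem}

\begin{proof}\hfill
\begin{enumerate}[(1)]
\item By induction on terms and formulas, using that $g$ is definable.

\item By the hypothesis, a term $u[\vec t/\vec x]$ is the variable $p$ exactly when $u$ is the variable $p$. So a sum is evaluated by the same clause before and after the substitution. Induction on $u$ now gives $\val_p(u[\vec t/\vec x],\rho)=\val_p(u,\rho')$ for all terms $u$. The claim for formulas follows by the usual induction, using (1) and the fact that $\vec t$ is free for $\vec x$.

\item We show by induction on the term $t$ of $\Lang_X$ that $\val_p(t[s],\rho)$ is the value of $t$ in $(M,g)$. If $t$ is $t_1+t_2$, then $t_2[s]$ is not a parameter, so the sum is evaluated as an addition. If $t$ is $X(t_1)$, then $t[s]$ consists of $t_1[s]$ followed by one link for each element of $s$. The link ``$+\,p$'' applies $g$, and each of the others adds $0$. The remaining cases are immediate. The claim for formulas follows because $C$ quantifies only over ordinary variables.\qedhere
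\end{enumerate}
\end{proof}

In point (2) the terms $t_i$ may well contain $p$. They are only forbidden to be $p$.

\begin{defi}[Realizability]
A state $r$ \emph{realizes} a formula $A$ of $\Lang$, written $r\Vdash A$, if $A$ is $p$-valid for every parameter $p\notin r$.
\end{defi}

This is modelled on the atomic clause of \cite{AB}: if the realizer has nothing to report about $p$, then it guarantees the formula under the reading at $p$.

\begin{exa}
The axiom $\forall y\,(x+Sy=S(x+y))\to x+Sp=S(x+p)$ need not be $p$-valid. Its premise is true, while its conclusion reads $x+Sp=S(g(x))$. By substituting $p$, the axiom has learned that ``$+\,p$'' obeys a law of addition. It has learned nothing about any other link, and $\{p\}$ realizes it.
\end{exa}

\begin{defi}[Assignment of Realizers]\label{def-assignment}
Let $\Proof$ be any proof of $\Calc$. We attach a state to each line of $\Proof$, according to its justification in Definition \ref{def-calculus}.
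\begin{enumerate}[(a)]
\item To an axiom of kind (1) or (3), or a basic axiom, we attach $\emptyset$.
\item To an axiom of kind (2), the set of those of $x,t$ which are parameters.
\item To an instance $A[\vec t/\vec x]$ of a basic axiom $A$, the set of those $t_i$ which are parameters.
\item To an induction axiom, $\{x\}$ if $x$ is a parameter, and $\emptyset$ otherwise.
\item To a Leibniz axiom, the set of those of $x,t,u$ which are parameters.
\item To the conclusion of a rule, the union of the states of its premises.
\end{enumerate}
We denote by $r(\Proof)$ the state attached to the last line.
\end{defi}

\begin{thm}[Adequacy Theorem]\label{theorem-adequacy}
If $\Proof$ is a proof of $A$ with $a$ axiom lines, then $r(\Proof)\Vdash A$ and $|r(\Proof)|\le ca$.
\end{thm}

\begin{proof}
Each axiom contributes at most $c$ parameters and the rules contribute none, which gives the bound. We show by induction along $\Proof$ that each line is $p$-valid for every parameter $p$ outside its state. The cases are numbered as in Definition \ref{def-calculus}.
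\begin{enumerate}[(1)]
\item Tautologies are $p$-valid, because the connectives have their usual meaning. For Modus Ponens, $p$ lies outside the states of both premises. So both premises are $p$-valid, and then so is the conclusion.

\item Neither $x$ nor $t$ is $p$. By Lemma \ref{lemma-reading}(2), $A[t/x]$ holds at $\rho$ exactly when $A$ holds with $x$ assigned the value $\val_p(t,\rho)$. Both axioms follow.

\item These axioms involve no substitution. They follow from the clauses for the quantifiers and from the fact that the truth of $B$ does not depend on the value of $x$, by Lemma \ref{lemma-reading}(1). This holds even if $x$ is $p$.

\item The three rules preserve $p$-validity for the same reason, again even if $x$ is $p$.

\item A basic axiom holds in $M$ and does not contain $p$, so it is $p$-valid. In a substitution instance, the variables $\vec x$ are ordinary and no $t_i$ is $p$. Hence the instance is $p$-valid by Lemma \ref{lemma-reading}(2).

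\item Fix $\rho$, and let $Y$ be the set of $m\in M$ such that $A$ holds under $\models_p$ when $x$ is assigned $m$. By Lemma \ref{lemma-reading}(1), $Y$ is definable from finitely many elements of $M$. None of $x$, $0$, $Sx$ is $p$. So, by Lemma \ref{lemma-reading}(2), the premises of the axiom say that $Y$ contains $0$ and is closed under successor. Then $Y=M$, by induction in $M$.

\item None of $x,t,u$ is $p$. If $t$ and $u$ have the same value at $\rho$, then $A[t/x]$ and $A[u/x]$ have the same truth value at $\rho$, by Lemma \ref{lemma-reading}(2).\qedhere
\end{enumerate}
\end{proof}

Approximations have free variables, and we also want a result about sentences. For a sentence $A$ of $\Lang_X$ and a state $s=\{p_1,\dots,p_N\}$, we define the sentence
\[\Cl_s(A):=\forall p_1\dots\forall p_N\,A[s]\]
if $\Calc$ has the first rule in Definition \ref{def-calculus}(4). Otherwise $\Calc$ has the second rule, and we put $\Cl_s(A):=(0=0\to\forall p_1\dots\forall p_N\,A[s])$.

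\begin{thm}[Cost of Learning]\label{theorem-cost}
Let $A$ be a sentence of $\Lang_X$ which is false in $(M,g)$, and let $s$ be a state with $N$ elements. Then:
\begin{enumerate}[\em(1)]
\item Every proof of $A[s]$ or of $\Cl_s(A)$ has at least $N/c$ axiom lines.
\item $\ell(\Cl_s(A))\ge N+N/c-1$.
\end{enumerate}
\end{thm}

\begin{proof}\hfill
\begin{enumerate}[(1)]
\item Let $p\in s$. By Lemma \ref{lemma-reading}(3), $A[s]$ is not $p$-valid, and hence neither is $\Cl_s(A)$. By Theorem \ref{theorem-adequacy}, any proof $\Proof$ of either formula has $s\subseteq r(\Proof)$, and so has at least $N/c$ axiom lines.

\item Let $\Proof$ be a shortest proof of $\Cl_s(A)$.

\emph{Claim. Every $p\in s$ is the quantified variable of some line of $\Proof$.} Suppose that $p$ is not. Evaluate formulas in $\NatSet$ in the ordinary way, with one exception: every formula of the form $\forall p\,C$ is declared false. Truth still depends only on the free variables. The ordinary substitution lemma still holds, because a substitution instance of $\forall p\,C$ is again of this form. The quantifiers displayed in the justifications of $\Proof$ bind variables other than $p$, so they keep their usual meaning. The basic axioms and their permitted instances do not quantify over $p$, and induction holds in $\NatSet$ for every property. Hence every line of $\Proof$ is true under all assignments. But $\Cl_s(A)$ is false, since $\forall p$ occurs in its displayed prefix. This proves the Claim.

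Let $\Proof$ have $a$ axioms, $u$ lines obtained by a rule with one premise, and $b$ lines obtained by Modus Ponens. A line has at most one quantified variable, and the last $b$ kinds of lines have none. So the Claim gives $a+u\ge N$. By minimality, each line other than the last is used as a premise. Thus $u+2b\ge a+u+b-1$, that is, $b\ge a-1$. By point (1),
\[a+u+b\ \ge\ N+a-1\ \ge\ N+N/c-1.\qedhere\]
\end{enumerate}
\end{proof}

From now on $g$ is the definable function with $g(z)=1$ if $z=\langle u,u\rangle$ for some $u$, and $g(z)=0$ otherwise. The map $\langle u,v\rangle$ is provably injective, because $(u+v)^2\le\langle u,v\rangle<(u+v+1)^2$. Hence $(M,g)\models H$ for every model $M$ of $\PA$.

\begin{exa}[Falsifying the Hypothesis]\label{example-refutation}
$\PA$ proves $\neg H[s]$ for every $s$. Indeed, $H[s]$ implies $(X\langle0,S0\rangle)[s]=0$. On the other hand $\langle0,S0\rangle\ne0$, and we may pass through the links one at a time, using $t\ne0\to t+p\ne0$. By Lemma \ref{lemma-instantiation} each link costs a bounded number of lines. So $\ell(\neg H[s])$ grows at most linearly in $|s|$. By Theorem \ref{theorem-cost}(1) it is at least $|s|/c$, so that bound is optimal up to a constant factor.
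\end{exa}

\begin{thm}[Main Theorem]\label{theorem-main}
For every Hilbert calculus for $\PA$ there is a number $k_0$ with the following property. For each $k\ge k_0$, the set of sentences of $\Lang$ having a proof with at most $k$ lines is $\Sigma^0_1$-complete under many-one reductions. In particular, $k$-provability in $\PA$ is undecidable.
\end{thm}

\begin{proof}
The set is recursively enumerable, since proofs can be enumerated. Let $W$ be a $\Sigma^0_1$-complete set, let $\sigma(x)$ be a Diophantine formula defining it, and let $A_n$ be the sentence $H\to\sigma(\num n)$.

Suppose that $n\in W$. By Theorem \ref{theorem-completeness}, $A_n[s]$ has a proof of length bounded independently of $n$ and $s$. So does $0=0\to A_n[s]$: apply Lemma \ref{lemma-instantiation} to the tautology $(H\to\sigma(d))\to(0=0\to(H\to\sigma(d)))$, where $d$ is a new constant, and use Modus Ponens. Then $|s|$ applications of a quantifier rule yield $\Cl_s(A_n)$. Thus there is a number $k_1$ such that, for all $n$ and $s$,
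\[n\in W\quad\Longrightarrow\quad\ell(\Cl_s(A_n))\le|s|+k_1.\]
If $n\notin W$, then $A_n$ is false in $(\NatSet,g)$. By Theorem \ref{theorem-cost}(2),
\[n\notin W\quad\Longrightarrow\quad\ell(\Cl_s(A_n))\ge|s|+|s|/c-1.\]
Put $k_0=k_1+c(k_1+2)$. Given $k\ge k_0$, fix a state $s$ with $|s|=k-k_1$. The first bound is then $k$. Since $|s|/c\ge k_1+2$, the second is at least $k+1$. So $n\mapsto\Cl_s(A_n)$ is the required reduction.
\end{proof}

\begin{rem}
By Example \ref{example-refutation}, all the sentences $\Cl_s(A_n)$ are theorems of $\PA$. The problem therefore stays undecidable when the input is given together with a proof. The theorem also holds if proofs are written as trees. In that case the bounded parts of our proofs remain bounded, the final $|s|$ inferences each have one premise, and the lower bound applies unchanged.
\end{rem}

For formulas with free variables the gap between the two cases is much wider. Let $|A|$ be the number of symbols of $A$, each variable counting as one symbol.

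\begin{cor}\label{cor-approximation}
There is an $\varepsilon>0$ such that no partial recursive function $f$ is defined and satisfies
\[\ell(A)\le f(A)\le\varepsilon\,|A|\,\ell(A)\]
on all sufficiently long theorems $A$ of $\PA$.
\end{cor}

\begin{proof}
Take $W,\sigma,A_n$ as above. Let $s_n$ consist of the first $n$ parameters, and let $B_n$ be the theorem $A_n[s_n]$. There is a constant $h$ with $n\le|B_n|\le hn$ for all $n\ge1$. Put $\varepsilon=1/(2chk_\sigma)$, and suppose that $f$ exists. Let $n$ be large. If $n\in W$, then $f(B_n)\le n/(2c)$ by Theorem \ref{theorem-completeness}. If $n\notin W$, then $f(B_n)\ge n/c$ by Theorem \ref{theorem-cost}(1). So $W$ would be decidable.
\end{proof}

\begin{cor}\label{cor-kreisel}
There is a number $k$ such that for every $m$ there is a formula $A(x)$ of $\Lang$, with further free variables, for which
\[\ell(A(\num n))\le k\ \text{ for all }n\in\NatSet,\qquad\text{and}\qquad m\le\ell(\forall xA(x))<\infty.\]
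\end{cor}

\begin{proof}
The set of Diophantine formulas $\sigma(x)$ true of all natural numbers is not recursively enumerable, since the set of indices of $\NatSet$ reduces to it. As $\PA$ is sound and recursively axiomatized, there is such a $\sigma$ with $\PA\nvdash\forall x\,\sigma(x)$. Let $M$ be a model of $\PA$ in which $\forall x\,\sigma(x)$ fails, and put $k=k_\sigma$.

Given $m$, take a state $s$ with $|s|=cm$, and let $A(x)$ be $H[s]\to\sigma(x)$. The bound on the instances is Theorem \ref{theorem-completeness}. The sentence $\forall x(H\to\sigma(x))$ is false in $(M,g)$, so $\ell(\forall xA(x))\ge m$ by Theorem \ref{theorem-cost}(1). Finally, $\forall xA(x)$ is provable by Example \ref{example-refutation}.
\end{proof}

\section{Conclusion and further work}\label{section-conclusion}

The Main Theorem shows that Parikh's decidability result \cite{Parikh} does not survive the passage from relation symbols to function symbols for $+$ and $\times$. It differs from the theorem of Buss \cite{Buss} in that the lower bound is semantic, so it does not require us to analyze the possible uses of induction. It differs from the results of Hrube\v{s} \cite{Hrubes} in that the language and the axioms of $\PA$ are left as they are: the extra symbol occurs only in ideal proofs, and is removed by approximation.

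From \cite{AB} we took the vocabulary of ideal oracles, their approximation over finite states, and realizers which report what must be learned and are merged by union. The role of the state is different here. In \cite{AB} the state grows until the approximation answers correctly the questions a computation asks, and a fixed point theorem shows that this happens. Our approximation is never correct. A larger state makes its failure more expensive to discover, and a count of the parameters learned takes the place of the fixed point theorem.

Several questions remain. We do not settle Kreisel's Conjecture. Since $H[s]$ is refutable, the formulas of Corollary \ref{cor-kreisel} are not counterexamples; they show only that the number of lines of the generalization cannot be bounded in terms of $k$. Likewise, we do not know whether the equations $\num a\times\num b=\num{ab}$ have proofs of bounded length without the hypothesis $H[s]$.

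Our upper bound uses induction axioms with free variables, as allowed in \cite{Kleene,Mendelson,Parikh}. It does not apply to calculi which admit only the universal closures of these axioms. We also leave open whether Corollary \ref{cor-approximation} holds for sentences. Finally, we have not tried to make $k_0$ small, and it would be interesting to locate the boundary with the decidable cases of \cite{SantosKahle}.

\end{document}
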